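\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[T1]{fontenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\be}{\beta}
\newcommand{\scal}[2]{\langle#1,#2\rangle}
\newcommand{\smallmat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{rem}[dfn]{Remark}
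\newtheorem{pro}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}

\begin{document}

\title{Tensor squares of congruence representations\\ and an explicit spectral gap for thin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\La$ be a finitely generated subgroup of $\SL_2(\Z)$ with critical exponent $\de>39/64$, and let $\varepsilon>0$. We prove that the small Laplace eigenvalues $s(1-s)$ of all the congruence covers of $\La\backslash\HH^2$ satisfy $s\leq\de/2+39/128+\varepsilon$, apart from those that come from one fixed level. This improves, in range and in strength, the explicit gaps of Gamburd ($\de>5/6$) and of Calder\'on and Magee ($\de>4/5$). It gives Selberg's constant $3/16$ whenever $\de<57/64$. The theorem holds in every dimension and for all moduli. For the Apollonian group, whose lowest eigenvalue is $0.9065\ldots$, it shows that the congruence spectrum below $0.931$ comes from one fixed level. We prove analogous results for continued fraction semigroups and for subgroups of the Lubotzky--Phillips--Sarnak groups.
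\end{abstract}

\smallskip{Thin groups; spectral gap; congruence subgroups.}

\section*{Introduction}

Let $\Ga$ be an arithmetic lattice acting on the hyperbolic space $\HH^n$, and let $\La\subset\Ga$ be a geometrically finite subgroup with critical exponent $\de>(n-1)/2$. Write $\la(s)=s(n-1-s)$. The spectrum of the Laplacian on a congruence cover $(\La\cap\Ga(q))\backslash\HH^n$ begins with the simple eigenvalue $\la(\de)$. To count or to sieve in an orbit of $\La$ one needs a lower bound for the next eigenvalue which is uniform in $q$. When $\La=\Ga$ very good bounds come from the theory of automorphic forms. When $\La$ is thin, that is of infinite index, this theory does not apply to $\La$. A gap of a definite and reasonable size has then been available only for $\de$ close to $n-1$. That excludes the two standard examples, the Apollonian group and Lubotzky's group generated by $\smallmat1301$ and $\smallmat1031$.

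Our purpose is to obtain an explicit gap for a much larger class of groups, containing these two, by deducing it from the gap of the ambient lattice. Suppose that the non-zero congruence spectrum of $\Ga$ is at least $\la(\si)$. A new eigenvalue $\la(s)$ for $\La$ belongs to an irreducible congruence representation $\rho$ of $\Ga$ of large dimension. It forces a matrix coefficient of $\rho$ to have a sum of size $e^{sR}$ over the ball of radius $R$ in $\La$. We cannot extend this sum from $\La$ to $\Ga$, because the coefficient oscillates. Its squared modulus, however, is non-negative, and it is a matrix coefficient of the congruence representation $\rho\otimes\bar\rho$. The trivial representation contributes only $1/\dim\rho$ to it. So the sum of the squares can be extended to $\Ga$, where it is $O(e^{\si R})$, and the Cauchy--Schwarz inequality gives $2s\leq\de+\si$ in the limit.

In the precise statement, a \emph{tower of exponent} $\si$ is a family $\calN$ of normal subgroups of finite index in $\Ga$ whose non-zero spectrum is at least $\la(\si)$; see definition \ref{df:tower}. The principal congruence subgroups form a tower of exponent $39/64$ in $\SL_2(\Z)$. They form a tower of exponent $39/32$ in $\SL_2(\mathcal O_K)$ for every imaginary quadratic field $K$.

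\begin{thm}\label{th:main}
Let $\Ga$ be a lattice acting on $\HH^n$, and let $\calN$ be a tower of exponent $\si$ in $\Ga$. Let $\La\subset\Ga$ be a geometrically finite subgroup with critical exponent $\de>\si$, and let
$$
\frac{\de+\si}2<\be\leq\de.
$$
Then there is $N_0\in\calN$ such that the following hold for every $N\in\calN$.
\begin{enumerate}
\item Every $L^2$ eigenfunction on $(\La\cap N)\backslash\HH^n$ with eigenvalue at most $\la(\be)$ is invariant under $\La\cap N_0$.
\item If $NN_0=\Ga$, then $(\La\cap N)\backslash\HH^n$ and $\La\backslash\HH^n$ have the same spectrum in $[0,\la(\be)]$, with the same multiplicities.
\end{enumerate}
\end{thm}

In the two towers above $N_0=\Ga(q_0)$, and the second assertion applies to every modulus prime to $q_0$. Here are some numerical cases.

\begin{cor}\label{co:num}
In each of the following cases there is a modulus $q_0$ such that the eigenfunctions of all the congruence covers of $\La\backslash\HH^n$ with eigenvalue at most $E$ are invariant under $\La\cap\Ga(q_0)$.
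\begin{enumerate}
\item $\La\subset\SL_2(\Z)$ is finitely generated with $\de<57/64$, and $E=3/16$.
\item $\La\subset\SL_2(\Z)$ is any finitely generated subgroup, and $E=0.157$.
\item $\La\subset\SL_2(\Z[i])$ is the Apollonian group, and $E=0.931$.
\end{enumerate}
\end{cor}

The second case includes the noncongruence subgroups of finite index. For Lubotzky's group the numerical value $\de\approx0.75$ of \cite{PS} gives $\la(\de)\approx0.187$ and $\la((\de+\si)/2)\approx0.217$.

We do not reach all the subgroups of $\SL_2(\Z)$ with $\de>1/2$. The range $1/2<\de\leq39/64$ is left open, and so is the bound $3/16-\varepsilon$ for $\de>57/64$. Both would follow from theorem \ref{th:main} and Selberg's eigenvalue conjecture. For the groups of Lubotzky, Phillips and Sarnak the Ramanujan bound is known, and there we obtain the analogue of $3/16$ for every finitely generated subgroup (theorem \ref{th:tree}).

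The problem goes back to Gamburd \cite{Gam}, who adapted the multiplicity argument of Sarnak and Xue \cite{SX}. He showed that if $\La\subset\SL_2(\Z)$ has $\de>5/6$, there are no new eigenvalues below $\la(5/6)=5/36=0.138\ldots$ at large prime levels. Magee \cite{Mag} treated higher dimensions, again for $\de$ close to $n-1$. For Schottky groups and moduli without small prime factors, Calder\'on and Magee \cite{CM} obtained the exponent $\de/6+2/3$ when $\de>4/5$. Our exponent $\de/2+39/128$ is smaller than this for every $\de\leq1$. Soares \cite{Soa} reached $\de>3/4$ for covers of type $\Ga_0(p)$, for almost all $p$, under the generalized Riemann hypothesis.

The mere existence of a gap is known much more generally, by the work of Bourgain and Gamburd \cite{BG}, of Bourgain, Gamburd and Sarnak \cite{BGS} and of Bourgain and Varj\'u \cite{BV}. For the Apollonian group see Varj\'u's appendix to \cite{BK}. The method of \cite{BG} can be made numerical, but the constants it produces are extremely small \cite{Kow}. We use neither product theorems nor the counting of lattice points in congruence subgroups. Passing to $\rho\otimes\bar\rho$ in order to have non-negative coefficients is a standard device. The closest precedent known to us for transferring a gap from a lattice to a subgroup of infinite index is Shalom's work \cite{Sha} on normal subgroups with amenable quotient.

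\subsection*{Notations and Conventions.}

We write $\HH=\HH^n$, with $n\geq2$, and fix $o\in\HH$. Groups acting on $\HH$ act properly discontinuously by orientation preserving isometries; a finite kernel is allowed. We put $|\ga|=\dist(o,\ga o)$ and $\La_R=\{\ga\in\La:|\ga|\leq R\}$. The critical exponent of $\La$ is the abscissa of convergence of $\sum_{\ga\in\La}e^{-s|\ga|}$. For $n=2$ we take $o=i$, so that $e^{|\ga|}=\|\ga\|^2$, where $\|\ga\|$ is the operator norm.

Representations are unitary and finite dimensional, and the Laplacian is non-negative. Implied constants may depend on $\Ga$, $\La$ and $\si$. They never depend on a representation or on a radius $R$.

\section{Background}

\subsection{Twisted Laplacians and ball averages.}

Let $\La$ act on $\HH$. Choose a measurable $\omega\geq0$ with $\sum_{\ga\in\La}\omega(\ga x)=1$, so that
\begin{equation}\label{eq:unfold}
\int_\HH\omega(x)\sum_{\ga\in\La}F(\ga^{-1}x)\,dx=\int_\HH F(x)\,dx.
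\end{equation}
Let $(\rho,V)$ be a representation of $\La$ with finite image. Denote by $L^2(\La,\rho)$ the Hilbert space of the functions $u\colon\HH\to V$ with $u(\ga x)=\rho(\ga)u(x)$ for $\ga\in\La$, under the scalar product $\int\omega(x)\scal{u(x)}{u'(x)}\,dx$. Up to a normalization it is a closed subspace of $L^2(\ker\rho\backslash\HH)\otimes V$, stable under the functional calculus of the Laplacian.

For $R\geq1$ let
$$
A_Ru(x)=\int_{\dist(x,y)\leq R}u(y)\,dy.
$$
Write the points of the spectrum as $\la(s)$, where $\mathrm{Re}\,s=(n-1)/2$ or $(n-1)/2<s\leq n-1$. By Selberg's theory of point-pair invariants, $A_R$ is a function of the Laplacian, with the real multiplier
$$
h_R(s)=\int_{B(o,R)}t^s\,d\vol .
$$
Here $t$ is the height in an upper half-space model in which $o$ has height $1$. For real $s$ the function $h_R$ is positive, convex and symmetric about $(n-1)/2$, and in general $|h_R(s)|\leq h_R(\mathrm{Re}\,s)$. The asymptotics of spherical functions give $h_R(s)\asymp e^{sR}$, uniformly on compact subsets of $((n-1)/2,n-1]$. Hence, for fixed $\si\in((n-1)/2,n-1)$,
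\begin{equation}\label{eq:mult}
|h_R(s)|\ll e^{\si R}\quad\text{if }\la(s)\geq\la(\si),\qquad
h_R(s)\asymp e^{sR}\quad\text{if }\si\leq s\leq n-1.
\end{equation}

\subsection{Towers.}

\begin{dfn}\label{df:tower}\rm
Let $\Ga$ be a lattice acting on $\HH$, and let $(n-1)/2<\si<n-1$. A \emph{tower of exponent $\si$} is a non-empty family $\calN$ of normal subgroups of finite index in $\Ga$ such that:
\begin{enumerate}
\item $\calN$ is closed under finite intersections;
\item for each $N\in\calN$, the spectrum of the Laplacian on the functions of mean zero in $L^2(N\backslash\HH)$ lies in $[\la(\si),\infty)$.
\end{enumerate}
A \emph{representation of the tower} is a representation of $\Ga$ which is trivial on some $N\in\calN$.
\end{dfn}

For the principal congruence subgroups we have the following known bounds.
\begin{itemize}
\item If $\Ga=\SL_2(\Z)$, the non-zero spectrum is at least $975/4096=\la(39/64)$, by Kim and Sarnak \cite{KS}.
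\item If $\Ga=\SL_2(\mathcal O_K)$ with $K$ imaginary quadratic, it is at least $975/1024=\la(39/32)$, by Blomer and Brumley \cite{BB}.
\item If $n\geq3$ and $\Ga$ is defined by a quadratic form over a totally real field, it is at least $(2n-3)/4=\la(n-3/2)$, by Burger and Sarnak \cite{BS}.
\end{itemize}
These bounds are the only arithmetic input in the applications of theorem \ref{th:main}.

\subsection{Geometrically finite groups.}

We call $\La$ geometrically finite if it has a convex fundamental polyhedron with finitely many sides. For $n=2$ this means that $\La$ is finitely generated. We use the following results of Patterson, Sullivan, and Lax and Phillips \cite{Sul,LP}. The spectrum of $\La\backslash\HH$ below $(n-1)^2/4$ consists of finitely many eigenvalues. If $\de\leq(n-1)/2$ there are none. If $\de>(n-1)/2$, the least one is $\la(\de)$, and
\begin{equation}\label{eq:count}
\#\La_R\ll e^{\de R}.
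\end{equation}

The next lemma says that a low eigenfunction cannot escape into the ends, uniformly in the twist.

\begin{lem}\label{le:mass}
Let $\La$ be geometrically finite and let $(n-1)/2<\si<\be_0\leq n-1$. There are a ball $D=B(o,r)$ and a constant $c>0$ with the following property. If $\rho$ has finite image and $u\in L^2(\La,\rho)$ is a unit eigenfunction with eigenvalue at most $\la(\be_0)$, then $\|1_{\La D}\,u\|^2\geq c$.
\end{lem}

\begin{proof}
The essential spectrum of $\La\backslash\HH$ lies strictly above $\la(\si)$. By the decomposition principle \cite{DL}, its infimum is the limit of the bottom of the Dirichlet spectrum outside larger and larger compact sets. So there is $r_0$ such that $\|\nabla g\|^2\geq\la(\si)\|g\|^2$ for every scalar $g\in H^1(\La\backslash\HH)$ which vanishes on $\La B(o,r_0)$.

Put $r=r_0+1$, $m=\|1_{\La D}u\|^2$ and
$$
\theta(x)=\frac\pi2\min\bigl(1,\max(0,\dist(x,\La o)-r_0)\bigr).
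$$
We have, almost everywhere,
$$
|\nabla(u\cos\theta)|^2+|\nabla(u\sin\theta)|^2=|\nabla u|^2+|\nabla\theta|^2|u|^2.
$$
The function $g=|u|\sin\theta$ is $\La$-invariant and satisfies $|\nabla g|\leq|\nabla(u\sin\theta)|$. Therefore
$$
\la(\si)(1-m)\leq\la(\si)\|g\|^2\leq\|\nabla g\|^2\leq\la(\be_0)+\frac{\pi^2}4m.
$$
Since $\la(\be_0)<\la(\si)$, this bounds $m$ from below.
\end{proof}

\section{Matrix coefficients}

In this section $\Ga$ is a lattice with a tower $\calN$ of exponent $\si$.

\subsection{Poincar\'e series}

Let $B=B(o,1)$. For $\ga\in\Ga$ and $R\geq1$ put
$$
c_R(\ga)=\vol\{(x,y)\in B\times B:\dist(x,\ga y)\leq R\}.
$$
This function is non-negative and finitely supported, and it equals $\vol(B)^2$ when $|\ga|\leq R-2$.

\begin{lem}\label{le:poincare}
Let $(\tau,W)$ be a representation of the tower. Let $w,w'\in W$, and let $w_0,w_0'$ be their orthogonal projections on $W^\Ga$. Then
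\begin{equation}\label{eq:poincare}
\Bigl|\sum_{\ga\in\Ga}c_R(\ga)\scal{\tau(\ga)w}{w'}\Bigr|
\ll e^{(n-1)R}\|w_0\|\|w'_0\|+e^{\si R}\|w\|\|w'\|.
\end{equation}
Moreover $\sum_\ga c_R(\ga)\gg e^{(n-1)R}$ for all large $R$.
\end{lem}

\begin{proof}
Define
$$
E_w(x)=\sum_{\ga\in\Ga}1_B(\ga^{-1}x)\,\tau(\ga)w.
$$
At most $\#\Ga_2$ terms are non-zero at any point. Hence $E_w\in L^2(\Ga,\tau)$ and $\|E_w\|\ll\|w\|$, with a constant independent of $\tau$. By \eqref{eq:unfold},
\begin{equation}\label{eq:pairing}
\scal{A_RE_w}{E_{w'}}=\int_B\scal{A_RE_w(x)}{w'}\,dx=\sum_{\ga\in\Ga}c_R(\ga)\scal{\tau(\ga)w}{w'}.
\end{equation}
The orthogonal decomposition $W=W^\Ga\oplus W_1$ is respected by $w\mapsto E_w$ and by $A_R$. On functions with values in $W^\Ga$ we use the trivial bound $\|A_R\|\leq\vol B(o,R)\ll e^{(n-1)R}$.

Now let $u\in L^2(\Ga,\tau)$ have values in $W_1$, and let $\tau$ be trivial on $N\in\calN$. The mean of $u$ over $N\backslash\HH$ is a $\Ga$-invariant vector of $W_1$, so it is zero. Thus the spectrum on these functions lies in $[\la(\si),\infty)$, and on them $\|A_R\|\ll e^{\si R}$ by \eqref{eq:mult}. This proves \eqref{eq:poincare}.

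For the last assertion take $\tau$ trivial and $w=w'=1$ in \eqref{eq:pairing}. The projection of $E_1$ on the constants is non-zero and contributes $\gg e^{(n-1)R}$. The rest contributes $O(e^{\si R})$.
\end{proof}

The following well-known consequence of a spectral gap replaces the usual lower bounds for the dimensions of representations of finite groups.

\begin{lem}\label{le:finite}
For each $d$, the tower has only finitely many irreducible representations of dimension $d$, up to equivalence.
\end{lem}

\begin{proof}
Suppose that there are infinitely many, all realized on $\C^d$, and fix a large $R$. The unitary group is compact, so two inequivalent ones satisfy $\|\rho(\ga)-\rho'(\ga)\|\leq\frac12$ on the support of $c_R$.

Let $\tau(\ga)X=\rho(\ga)X\rho'(\ga)^{-1}$ on the $d\times d$ matrices with the Hilbert--Schmidt norm. This is a representation of the tower, and it has no invariant vectors by Schur's lemma. The unit vector $w=d^{-1/2}\,\mathrm{Id}$ satisfies $\mathrm{Re}\scal{\tau(\ga)w}w\geq\frac12$ on the support of $c_R$. Lemma \ref{le:poincare} gives $e^{(n-1)R}\ll e^{\si R}$, which is false for large $R$.
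\end{proof}

\subsection{A mean square estimate}

\begin{pro}\label{pr:square}
Let $(\rho,V)$ be an irreducible representation of the tower, of dimension $d$. For all $\xi,\eta\in V$ and $R\geq0$,
$$
\sum_{\ga\in\Ga_R}|\scal{\rho(\ga)\xi}\eta|^2\ll\Bigl(\frac{e^{(n-1)R}}d+e^{\si R}\Bigr)\|\xi\|^2\|\eta\|^2.
$$
\end{pro}

\begin{proof}
We may assume that $\xi$ and $\eta$ are unit vectors. Let $\tau$ be the action of $\Ga$ by conjugation on $\End(V)$, with the Hilbert--Schmidt norm. It is a representation of the tower. Let $w$ and $w'$ be the orthogonal projectors on $\C\xi$ and $\C\eta$. They are unit vectors of $\End(V)$, and
$$
\scal{\tau(\ga)w}{w'}=|\scal{\rho(\ga)\xi}\eta|^2\geq0 .
$$
By Schur's lemma the invariants of $\tau$ are the scalars. So $w_0=w_0'=d^{-1}\mathrm{Id}$ and $\|w_0\|\|w_0'\|=1/d$.

Apply \eqref{eq:poincare} with $R+2$ in place of $R$. All the terms on the left are non-negative, and $c_{R+2}=\vol(B)^2$ on $\Ga_R$. The estimate follows.
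\end{proof}

The point of this estimate is that it controls the norm of $\rho(a)$ for an arbitrary element $a$ of the group ring, and not just for a radial one.

\begin{cor}\label{co:norm}
Let $t>\si$, and let $a\colon\Ga\to\C$ be supported on $\Ga_R$. If $\rho$ is an irreducible representation of the tower with $\dim\rho\geq e^{(n-1-\si)R}$, then
$$
\Bigl\|\sum_\ga a(\ga)\rho(\ga)\Bigr\|\ll_t\Bigl(\sum_\ga|a(\ga)|^2e^{t|\ga|}\Bigr)^{1/2}.
$$
\end{cor}

\begin{proof}
Let $\xi,\eta$ be unit vectors. For the integers $0\leq j\leq R+1$, proposition \ref{pr:square} gives $\sum_{\ga\in\Ga_j}|\scal{\rho(\ga)\xi}\eta|^2\ll e^{\si j}$. Summing over the shells $j-1<|\ga|\leq j$ we get
$$
\sum_{\ga\in\Ga_R}e^{-t|\ga|}|\scal{\rho(\ga)\xi}\eta|^2\ll_t1.
$$
Now apply the Cauchy--Schwarz inequality to $\sum a(\ga)\scal{\rho(\ga)\xi}\eta$.
\end{proof}

\subsection{Expanders and transfer operators}

The first application needs no geometric finiteness.

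\begin{cor}\label{co:exp}
Let $\La\subset\Ga$ be generated by a finite symmetric set $S$, and suppose that its critical exponent satisfies $\de>\si$. Then the Cayley graphs of the groups $\La/(\La\cap N)$ with respect to $S$, for $N\in\calN$, form a family of expanders.
\end{cor}

\begin{proof}
Fix $t\in(\si,\de)$. By the definition of $\de$, the ratio $\#\La_R/e^{tR}$ is unbounded. By corollary \ref{co:norm} we can therefore fix $R$ so that the average of $\rho$ over $\La_R$ has norm at most $\frac12$ for every irreducible $\rho$ of the tower of sufficiently large dimension. The elements of $\La_R$ are words of bounded length in $S$. So in such a representation every unit vector is moved by a fixed amount by some element of $S$.

By lemma \ref{le:finite} only finitely many irreducible representations remain. In each of them the same holds on the orthogonal complement of the $\La$-invariant vectors. Finally, the functions of mean zero on $\La/(\La\cap N)$ form a $\La$-submodule of $\C[\Ga/N]$ without invariant vectors.
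\end{proof}

\begin{rem}\rm
This gives a short solution of Lubotzky's 1--2--3 problem, which was first solved in \cite{BG}. The group $\La$ generated by $\smallmat1301$ and $\smallmat1031$ is free on these generators, and
$$
\smallmat1{3a}01\smallmat10{-3b}1=-\smallmat{3a}{-1}10\smallmat{3b}{-1}10
$$
has norm at most $(3|a|+1)(3|b|+1)$. We have
$$
\sum_{a\neq0}(3|a|+1)^{-4/3}\geq2\int_1^\infty(3x+1)^{-4/3}\,dx=2\cdot4^{-1/3}>1.
$$
Hence $\sum_{\ga\in\La}\|\ga\|^{-4/3}$ diverges, and $\de\geq2/3>39/64$.
\end{rem}

Corollary \ref{co:norm} applies equally well to semigroups. Let $\calA$ be a finite set of at least two positive integers, and put $\ga_a=\smallmat011a$. Let $W_m\subset\SL_2(\Z)$ be the set of products of $2m$ matrices $\ga_a$ with $a\in\calA$; distinct words give distinct matrices. The abscissa of convergence $\de_\calA$ of $\sum_m\sum_{\ga\in W_m}\|\ga\|^{-2s}$ is the Hausdorff dimension of the set of continued fractions with partial quotients in $\calA$.

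Let $U$ be the disc $|z-1|<\frac32$. For $z\in U$ we have $\mathrm{Re}(a+z)\geq\frac12$, so every $\ga_a$ maps $U$ into the disc $|z-1|\leq1$. Given a representation $(\rho,V)$ of $\SL_2(\Z)$, the transfer operator acts on the bounded holomorphic functions $F\colon U\to V$ by
$$
\calL_{s,\rho}F(z)=\sum_{\ga\in W_1}(c_\ga z+d_\ga)^{-2s}\rho(\ga)^{-1}F(\ga z),
$$
where $(c_\ga,d_\ga)$ is the bottom row of $\ga$.

\begin{thm}\label{th:transfer}
Let $\calK$ be a compact subset of the half-plane
$$
\mathrm{Re}\,s>\frac{\de_\calA}2+\frac{39}{128}.
$$
For all but finitely many irreducible congruence representations $\rho$ of $\SL_2(\Z)$, the operator $\calL_{s,\rho}$ has spectral radius less than $1$ for every $s\in\calK$.
\end{thm}

This half-plane extends to the left of $\de_\calA$ as soon as $\de_\calA>39/64$. That is the case whenever $\calA\supset\{1,2,3\}$, since $\de_{\{1,2,3\}}=0.705\ldots$.

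\begin{proof}
Let $s_0=\min_\calK\mathrm{Re}\,s$, and choose $t>39/64$ with $2s_0-t>\de_\calA$. The power $\calL_{s,\rho}^m$ is given by the same formula with $W_m$ in place of $W_1$. For $\ga\in W_m$ we have $0\leq c_\ga\leq d_\ga$ and $d_\ga\asymp\|\ga\|$. So $\mathrm{Re}(c_\ga z+d_\ga)\geq d_\ga/2$ on $U$, and
$$
|(c_\ga z+d_\ga)^{-2s}|\ll_\calK\|\ga\|^{-2s_0}.
$$
Let $\sup_U|F|\leq1$ and write $F(z)=\sum_jv_j(z-1)^j$, so that $\|v_j\|\leq(2/3)^j$. Then
$$
\calL_{s,\rho}^mF(z)=\sum_{j\geq0}\Bigl(\sum_{\ga\in W_m}(c_\ga z+d_\ga)^{-2s}(\ga z-1)^j\rho(\ga^{-1})\Bigr)v_j .
$$
Apply corollary \ref{co:norm} to each inner sum, using $|\ga z-1|\leq1$ and $|\ga^{-1}|=|\ga|$. If $\dim\rho$ is large in terms of $m$, we find
$$
\|\calL_{s,\rho}^m\|\ll_{\calK,t}\Bigl(\sum_{\ga\in W_m}\|\ga\|^{-2(2s_0-t)}\Bigr)^{1/2}.
$$
The sum on the right is the $m$-th term of a convergent series. Fix $m$ so large that the bound is less than $1$, and apply lemma \ref{le:finite}.
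\end{proof}

\section{Small eigenvalues}

\subsection{Rotations of the sphere and Ramanujan graphs}

We first treat the discrete analogue, where the ambient gap is optimal. In this subsection only, $\Ga$ is the following group and $|\ga|$ is the word length.

Let $p\equiv1\bmod4$ be a prime. Let $S$ be the set of the $p+1$ integral quaternions of norm $p$ whose real part is odd and positive. We use these results of Lubotzky, Phillips and Sarnak \cite{LPS1,LPS2}.
\begin{itemize}
\item The image of $S$ in $\SO(3)$ is a symmetric free generating set of a group $\Ga$.
\item The operator $\sum_{\ga\in S}\ga$ has norm at most $2\sqrt p$ in every non-trivial irreducible representation of $\SO(3)$.
\item For large primes $q\equiv1\bmod4$, the group $\Ga$ maps to $\PGL_2(\F_q)$. In the regular representation of the image, all eigenvalues of $\sum_{\ga\in S}\ga$ other than $\pm(p+1)$ are at most $2\sqrt p$ in absolute value.
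\end{itemize}
Call $\rho$ \emph{admissible} if it is an irreducible representation of $\SO(3)$ or of one of these finite images.

For a subgroup $\La\subset\Ga$ consider the functions $u\colon\Ga\to V$ which satisfy $u(\ga g)=\rho(\ga)u(g)$ for $\ga\in\La$ and are square summable on $\La\backslash\Ga$. On this space let $T_\rho u(g)=\sum_{x\in S}u(gx)$.

\begin{thm}\label{th:tree}
Let $\La\subset\Ga$ be finitely generated, with $\#\La_m\leq p^{\de m+o(m)}$ for some $\de\in[\frac12,1]$. Put $\be_0=\frac\de2+\frac14$. As $\rho$ runs through the admissible representations,
$$
\limsup_{\dim\rho\to\infty}\|T_\rho\|\leq p^{\be_0}+p^{1-\be_0}\leq p^{3/4}+p^{1/4}.
$$
\end{thm}

\begin{proof}
The sum of the elements of length $m$ in $\Ga$ is a polynomial $P_m$ in $\sum_{\ga\in S}\ga$. One has $|P_m(x)|\leq(m+1)p^{m/2}$ for $|x|\leq2\sqrt p$. For even $m$ and $|x|=p^s+p^{1-s}$ with $s>\frac12$, one has $P_m(x)\geq p^{sm}$.

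On $\End(V)$ the eigenvalue $p+1$ belongs to the invariant vectors. The eigenvalue $-(p+1)$ belongs to the vectors that transform by $(-1)^{|\ga|}$. By Schur's lemma each of these two spaces is zero or is spanned by a unitary operator. So the projection of a rank one projector on each has squared norm at most $1/d$, where $d=\dim\rho$. As in proposition \ref{pr:square} we obtain, for unit vectors $\xi$ and $\eta$,
\begin{equation}\label{eq:treesq}
\sum_{|\ga|=m}|\scal{\rho(\ga)\xi}\eta|^2\leq\frac{2(p+1)p^{m-1}}d+(m+1)p^{m/2}.
\end{equation}

Since $\La$ is finitely generated, the Schreier graph $\La\backslash\Ga$ becomes a forest after removing finitely many vertices. Let $C\subset\Ga$ be a set of representatives for them. Then $T_\rho$ is a finite rank perturbation of an operator of norm at most $2\sqrt p$.

Fix $\be>\be_0$ and suppose that $\|T_\rho\|\geq p^\be+p^{1-\be}$ for some $\rho$ of arbitrarily large dimension. For each such $\rho$ there is a unit eigenvector $u$ whose eigenvalue has at least this absolute value. Let $v=1_{\La C}u$. From
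$$
|\scal{T_\rho u}u|\leq2\sqrt p+2(p+1)\|v\|
$$
we get $\scal vu=\|v\|^2\geq c$, where $c>0$ does not depend on $\rho$. For even $m$ the spectral theorem gives
$$
c^2p^{\be m}-(m+1)p^{m/2}\leq\scal{P_m(T_\rho)v}v
=\sum_{x,y\in C}\ \sum_{\substack{\ga\in\La\\|x^{-1}\ga y|=m}}\scal{\rho(\ga)u(y)}{u(x)}.
$$
Take $d\geq p^{m/2}$. By the Cauchy--Schwarz inequality and \eqref{eq:treesq}, the right hand side is at most $p^{\de m/2+m/4+o(m)}$. Since $\be>\be_0\geq\frac12$, this is impossible for large $m$.
\end{proof}

\subsection{Twisted eigenfunctions}

We return to the hypotheses of theorem \ref{th:main}, and put $\be_0=(\de+\si)/2$. Note that $\si<\be_0<\de$.

\begin{pro}\label{pr:twisted}
There is a constant $C$, depending only on $\Ga$, $\La$ and $\si$, with the following property. Let $\rho$ be an irreducible representation of the tower, of dimension $d$. Suppose that $\la(s)$, with $s>(n-1)/2$, is an eigenvalue of the Laplacian on $L^2(\La,\rho|_\La)$. Then
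$$
s\leq\frac{\de+\si}2+\frac C{\log2d}.
$$
\end{pro}

\begin{proof}
We may assume that $s\geq\be_0$. Let $u$ be a unit eigenfunction. Take $D=B(o,r)$ and $c$ from lemma \ref{le:mass}, and put
$$
v=1_{\La D}\,u,\qquad R=1+\frac{\log d}{n-1-\si}.
$$
We estimate $\scal{A_Rv}v$ from both sides.

We have $\|v\|\leq1$ and $\scal vu\geq c$. By \eqref{eq:mult} the multiplier of $A_R$ is at least $-O(e^{\si R})$ on the whole spectrum. Splitting $v$ into its component along $u$ and the orthogonal one, we obtain
\begin{equation}\label{eq:lower}
\scal{A_Rv}v\geq c^2h_R(s)-O(e^{\si R}).
\end{equation}

On the other hand, the function $x\mapsto|\scal{A_Rv(x)}{v(x)}|$ is $\La$-invariant and supported on $\La D$. By \eqref{eq:unfold}, its integral against $\omega$ is at most its integral over $D$. For $x\in D$, the part of $B(x,R)$ where $v\neq0$ is covered by the sets $\ga D$ with $\ga\in\La_{R+2r}$. Hence
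$$
|\scal{A_Rv}v|\leq\int_D\int_D\sum_{\ga\in\La_{R+2r}}|\scal{\rho(\ga)u(y)}{u(x)}|\,dx\,dy.
$$
We apply the Cauchy--Schwarz inequality to the sum and then enlarge its range from $\La$ to $\Ga$. This bounds it by
$$
(\#\La_{R+2r})^{1/2}\Bigl(\sum_{\ga\in\Ga_{R+2r}}|\scal{\rho(\ga)u(y)}{u(x)}|^2\Bigr)^{1/2}.
$$
By our choice of $R$ we have $e^{(n-1)R}/d\ll e^{\si R}$. So \eqref{eq:count} and proposition \ref{pr:square} show that this is $O(e^{(\de+\si)R/2}|u(x)||u(y)|)$. Each point of $\HH$ lies in boundedly many translates of $D$, so $\int_D|u|\ll\|u\|=1$. Therefore
\begin{equation}\label{eq:upper}
|\scal{A_Rv}v|\ll e^{\be_0R}.
\end{equation}

Since $\si<\be_0$, the estimates \eqref{eq:mult}, \eqref{eq:lower} and \eqref{eq:upper} give $e^{sR}\ll e^{\be_0R}$. Thus $s-\be_0\ll1/R$, as claimed.
\end{proof}

\subsection{Proof of theorem \ref{th:main}}

By proposition \ref{pr:twisted}, the irreducible representations $\rho$ of the tower for which $L^2(\La,\rho|_\La)$ has an eigenvalue at most $\la(\be)$ have bounded dimension. By lemma \ref{le:finite} they form a finite set $\mathcal F$, up to equivalence. Choose $N_0\in\calN$ on which all of them are trivial.

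Let $N\in\calN$, and let $f$ be an $L^2$ eigenfunction on $(\La\cap N)\backslash\HH$ with eigenvalue at most $\la(\be)$. Consider the function
$$
u(x)=\sum_{\ga\in\La/(\La\cap N)}f(\ga^{-1}x)\,[\ga N],
$$
with values in the regular representation $\C[\Ga/N]$. It is $\La$-equivariant and square integrable, and it is an eigenfunction with the same eigenvalue as $f$. Decompose $\C[\Ga/N]$ into irreducible representations of $\Ga$. The components of $u$ in those which are not in $\mathcal F$ vanish.

It follows that $N_0$ fixes all the values of $u$. So $u(\ga x)=u(x)$ for $\ga\in\La\cap N_0$. Since $f(x)$ is the coefficient of $[N]$ in $u(x)$, the first assertion follows.

If $NN_0=\Ga$, the values of $u$ are fixed by all of $\Ga$, and therefore $f$ is $\La$-invariant. Conversely, every $L^2$ eigenfunction on $\La\backslash\HH$ lifts to the finite cover. Both spectra are discrete in $[0,\la(\be)]$, so the second assertion follows. \qed

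\begin{proof}[Proof of corollary \ref{co:num}]
Let $\La\subset\SL_2(\Z)$. If $\de\leq39/64$, the whole spectrum of every finite cover is at least $975/4096>3/16$, and there is nothing to prove. Otherwise theorem \ref{th:main} applies, with $\be_0=\de/2+39/128$. It then suffices to check that $E<\la(\be_0)$. If $\de<57/64$, then $\be_0<3/4$ and $\la(\be_0)>3/16$. In all cases $\be_0\leq103/128$, and $\la(103/128)=2575/16384>0.157$.

The orientation preserving part of the Apollonian group lifts to a geometrically finite subgroup of $\SL_2(\Z[i])$, see \cite{BK}. Its critical exponent is $\de=1.30568\ldots$, see \cite{VW}. This exceeds $\si=39/32$, and we find $\be_0<1.2623$. Hence $\la(\be_0)>1-0.2623^2>0.931$.
\end{proof}

\end{document}
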